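\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{ltheorem}{Theorem}
\renewcommand{\theltheorem}{\Alph{ltheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Diff}{\mathrm{Diff}}
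\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\supp}{supp}

\title[Absolute continuity without expansion in the past]{Absolute continuity of stationary measures on surfaces without expansion in the past}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study dissipative perturbations of an area preserving random dynamical system on a closed surface which is uniformly expanding on average in the future (UEF). We prove that their ergodic stationary measures are finitely supported or absolutely continuous. Earlier results also required uniform expansion in the past (UEP), which does not follow from UEF. The absolutely continuous stationary measure is unique and equivalent to area. Its density and the reciprocal of its density tend to $1$ in every $L^p$, $p<\infty$, as the perturbation tends to zero. Every orbit is finite or dense. The main new ingredient is a rigidity theorem: if area is invariant, ergodic and hyperbolic, then the unstable direction is non-random if and only if the stable direction is non-random.
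\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A group of diffeomorphisms of a closed manifold need not preserve any probability measure, but every random walk on it has stationary measures. Classifying them is a standard route to orbit closures and equidistribution, as in \cite{BQ11,BFLM11}. On surfaces, Brown and Rodriguez Hertz \cite{BH17} showed that an ergodic hyperbolic stationary measure with random stable direction is finitely supported or SRB. For dissipative systems an SRB measure may be singular, and absolute continuity is usually obtained by assuming that the unstable direction is random as well. We show that near the conservative regime this second assumption is unnecessary.

\subsection{Motivation and main results}

Let $S$ be a closed connected Riemannian surface whose area measure $m$ has mass $1$. Let $\Diff^2_m(S)$ be the group of $C^2$ diffeomorphisms preserving $m$. Fix an arbitrarily large constant $L$, set
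\[
\cD_L=\{f\in\Diff^2(S):\|f\|_{C^2}\le L,\ \|f^{-1}\|_{C^2}\le L\},
\]
and let $\cP_L$ be the space of Borel probability measures on $\cD_L$ with the weak* topology. A probability measure $\nu$ on $S$ is \emph{$\mu$-stationary} if $\int f_*\nu\,d\mu(f)=\nu$. We call $\mu\in\cP_L$ \emph{uniformly expanding on average in the future} (UEF) if, for some $N$,
\[
\inf_{v\in T^1S}\int\log\|Df\,v\|\,d\mu^{*N}(f)>0.
\]
We call it \emph{uniformly expanding on average in the past} (UEP) if its image under $f\mapsto f^{-1}$ is UEF.

Brown, Lee, Obata and Ruan \cite[Theorem B]{BLOR25} proved the following. If $\mu$ is supported on $\Diff^2_m(S)$ and is both UEF and UEP, then for all $\mu'$ near $\mu$ every ergodic $\mu'$-stationary measure is finitely supported or absolutely continuous. Our main theorem removes UEP and strengthens the conclusion.

\begin{ltheorem}\label{thm:A}
Let $\mu\in\cP_L$ be UEF and supported on $\Diff^2_m(S)$. There is a neighborhood $\cV$ of $\mu$ in $\cP_L$ such that every $\mu'\in\cV$ has a stationary measure $\nu_{\mu'}=\rho_{\mu'}m$ with the following properties.
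\begin{enumerate}
\item Every ergodic $\mu'$-stationary measure is finitely supported or equal to $\nu_{\mu'}$.
\item $\rho_{\mu'}>0$ almost everywhere.
\item For every $1\le p<\infty$,
\[
\lim_{\mu'\to\mu}\Big(\|\rho_{\mu'}-1\|_{L^p(m)}+\|1/\rho_{\mu'}-1\|_{L^p(m)}\Big)=0 .
\]
\end{enumerate}
\end{ltheorem}

As in \cite{BLOR25}, the measure $\mu'$ may give small mass to diffeomorphisms that are far from preserving area. Let $\Gamma_{\mu'}$ be the semigroup generated by $\supp\mu'$.

\begin{ltheorem}\label{thm:B}
In the setting of Theorem \ref{thm:A}, one can choose $\cV$ so that for every $\mu'\in\cV$ and every $x$ with infinite $\Gamma_{\mu'}$-orbit,
\[
\lim_{n\to\infty}\frac1n\sum_{j=0}^{n-1}(\mu')^{*j}*\delta_x=\nu_{\mu'}.
\]
In particular, every $\Gamma_{\mu'}$-orbit is finite or dense.
\end{ltheorem}

The corresponding orbit classification in \cite{BLOR25} assumes UEP, and also that $\nu_{\mu'}$ has full support.

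The role of UEP is to make the unstable direction depend on the past. The next theorem shows that, for the measure $m$, this dependence is forced by the dependence of the stable direction on the future. It needs no uniform expansion. An Oseledets direction is called \emph{non-random} if it is almost surely a function of the point of $S$ alone.

\begin{ltheorem}\label{thm:C}
Let $\mu\in\cP_L$ be supported on $\Diff^2_m(S)$. Suppose that $m$ is ergodic and has nonzero Lyapunov exponents. Then its unstable direction is non-random if and only if its stable direction is non-random.
\end{ltheorem}

\begin{cor}\label{cor:det}
Let $f\in\Diff^2_m(S)$ be ergodic with nonzero Lyapunov exponents and Oseledets splitting $E^u_f\oplus E^s_f$. If $g\in\Diff^2_m(S)$ preserves $E^u_f$ almost everywhere, then it preserves $E^s_f$ almost everywhere.
\end{cor}

\subsection{Examples}

\begin{example}[UEF does not imply UEP]\label{ex:1}
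Let $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ and $B_i=\left(\begin{smallmatrix}1&i\\0&1\end{smallmatrix}\right)$, $i=1,2,3$, act on $\TT^2$. Let $E^\pm$ be the eigenlines of $A$, with eigenvalues $\Lambda^{\pm1}$, $\Lambda>1$. Use coordinates $(u,s)$ along $E^+\oplus E^-$. For each $i$, some shear $(u,s)\mapsto(u,s+c_iu)$ sends $B_iE^+$ to $E^+$.

Take a compactly supported area preserving flow of $\RR^2$ whose time-$\epsilon$ map is $(u,s)\mapsto(u,s+\epsilon u)$ near $0$. Conjugate this map by $(u,s)\mapsto r(u,c_is/\epsilon)$, with $r$ small. We obtain $k_i\in\Diff^\infty_m(\TT^2)$ which equals the $i$-th shear near $0$, and whose derivative moves the line $E^-$ by $O(\epsilon^2)$ everywhere. Fix a small $\epsilon$, and let $\mu$ be uniform on the three maps $f_i=A^n\circ k_i\circ B_i$.

The line fields $D(k_i\circ B_i)^{-1}E^-$ are pairwise transverse, so each unit vector $v$ makes a definite angle with at least two of them. Hence $\sum_i\log\|Df_i\,v\|\ge n\log\Lambda-O(1)$, and $\mu$ is UEF for large $n$. However, every $f_i^{-1}$ fixes $0$, and its derivative there preserves and contracts $E^+$. So $\mu$ is not UEP.
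\end{example}

\begin{example}[UEP cannot replace UEF]
The uniform measure on the maps $f_i^{-1}$ is UEP. Compose $f_1^{-1}$ with an arbitrarily small translation along $E^+$. The three maps then restrict to affine contractions of a short segment, with no common fixed point. The associated self-similar measure is ergodic, stationary, non-atomic and singular.
\end{example}

\begin{example}[Theorem \ref{thm:A}(3) fails for $p=\infty$]
Compose each $f_i$ with a diffeomorphism close to the identity which fixes $0$ and has Jacobian $j<1$ there. By stationarity, the essential lower limit $a$ of $\rho_{\mu'}$ at $0$ satisfies $a\ge a/j$. Thus $a\in\{0,\infty\}$, and $\rho_{\mu'}$ or $1/\rho_{\mu'}$ is unbounded.
\end{example}

\subsection{Relation with other works}

For conservative $\mu'$, Theorems \ref{thm:A} and \ref{thm:B} are due to Chung \cite{Chu20}, building on \cite{BH17,DK07}. In the dissipative case, absolute continuity was obtained in \cite{BLOR24,BLOR25} by Tsujii's transversality method \cite{Tsu05}, and by DeWitt and Dolgopyat \cite{DD25} through a spectral gap.

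The closest later result is that of B\'enard and Zhang \cite{BZ26}. On surfaces, under UEF and UEP, they show that the density lies in a Sobolev space of positive order, and they remove the Ces\`aro average. We do not address these two refinements. Their general theorem holds in any dimension and has a weaker, but still nontrivial, hypothesis on the inverse walk. It only places the stationary measure in Sobolev spaces of negative order, and they announce singular examples on $\TT^3$ within its scope. Ergodicity of volume and absolute continuity of invariant measures in higher dimension are studied in \cite{DDZ26,BEFH26}. Non-random Oseledets directions are analyzed for projective surfaces in \cite{CD20} and for random Anosov diffeomorphisms in \cite{BS26}. We know of no earlier version of Theorem \ref{thm:C} for general $C^2$ diffeomorphisms.

Here is the idea of its proof. If the unstable direction is non-random, then so are the unstable manifolds and their affine structures. The homoclinic points of $x$ form a subset of its unstable manifold. The affine shape of this subset is preserved by the dynamics and does not depend on the past, so it carries almost no information about the random word. On the other hand, this shape and the unstable manifold allow one to guess two points of a common stable manifold. If the stable direction is random, such a guess requires information at a linear rate.

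Under UEF, Theorem \ref{thm:C} excludes invariant measures on the projective bundle over $m$. We use this to exclude almost invariant functions, as in the classical spectral gap argument for toral automorphisms (see \cite{FS99}), with the defect measures of Tartar and G\'erard \cite{Tar90,Ger91} in place of Fourier series. Invariant measures on the projective bundle may still exist over finite orbits, as in Example \ref{ex:1}. A version of the Lasota--Yorke inequality of \cite{DD25} prevents mass from concentrating there.

\subsection{Organization of this paper}

Section \ref{sec:prelim} collects background. Theorem \ref{thm:C} is proved in Sections \ref{sec:loops} and \ref{sec:C}. Section \ref{sec:LY} contains the Lasota--Yorke inequality, and Section \ref{sec:almost} treats almost invariant functions. Theorems \ref{thm:A} and \ref{thm:B} are proved in Section \ref{sec:main}.

\section{Preliminaries on random dynamical systems}\label{sec:prelim}

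\subsection{Skew extension and uniform expansion}

For $\omega=(\omega_j)_{j\in\ZZ}\in\cD_L^\ZZ$, write $\omega^-=(\omega_j)_{j<0}$ and $\omega^+=(\omega_j)_{j\ge0}$. Let $\sigma$ be the shift. On $\Omega=\cD_L^\ZZ\times S$ define $F(\omega,x)=(\sigma\omega,\omega_0(x))$, and write $F^n(\omega,x)=(\sigma^n\omega,f^n_\omega(x))$ for $n\in\ZZ$. We use two known results.

\begin{theorem}[\cite{BH17}]\label{thm:BH}
Let $\mu\in\cP_L$ and let $\nu$ be an ergodic $\mu$-stationary measure with one positive and one negative Lyapunov exponent. Then $\nu$ is finitely supported, or its stable direction is non-random, or it is SRB.
\end{theorem}

\begin{theorem}[\cite{DK07,Chu20}]\label{thm:erg}
If $\mu\in\cP_L$ is UEF and supported on $\Diff^2_m(S)$, then $m$ is ergodic.
\end{theorem}

The derivatives of the maps in $\cD_L$ are equicontinuous, so UEF is an open condition in $\cP_L$, with locally uniform constants. If $\mu$ is UEF, then for all small $\delta>0$,
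\begin{equation}\label{eq:moment}
\sup_{v\in T^1S}\int\|Df\,v\|^{-\delta}\,d\mu^{*n}(f)\longrightarrow0\quad\text{exponentially fast.}
\end{equation}
Indeed, the left side is submultiplicative in $n$, and it is less than $1$ for $n=N$ by a Taylor expansion in $\delta$; see \cite{DK07}. Conversely, \eqref{eq:moment} implies UEF by Jensen's inequality.

\subsection{Stable and unstable manifolds}

From here to the end of the proof of Theorem \ref{thm:C}, we assume its hypotheses. Then $\PP=\mu^\ZZ\times m$ is $F$-invariant and ergodic. The direction $E^u_\omega(x)$ and the global Pesin manifold $W^u_\omega(x)$ depend only on $(\omega^-,x)$. Likewise $E^s_\omega(x)$ and $W^s_\omega(x)$ depend only on $(\omega^+,x)$. We call these manifolds \emph{leaves}. Dots denote derivatives of curves, and $v\wedge w$ denotes the area spanned by two vectors.

We need the following standard facts of Pesin theory, which also hold with the roles of stable and unstable exchanged. See \cite{LQ95,LY88,BH17} for random systems, and \cite[Chapter 8]{BP07} for the holonomy Jacobian.

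\smallskip\noindent\textbf{(P1) Affine parameters.}
For a.e.\ $(\omega,x)$ and every nonzero $v\in E^u_\omega(x)$, there is a unique $C^1$ parametrization $\Phi=\Phi_{\omega,v}\colon\RR\to W^u_\omega(x)$ such that $\dot\Phi(0)=v$ and
\[
\lim_{n\to\infty}\|Df^{-n}_\omega\dot\Phi(t)\|/\|Df^{-n}_\omega v\|=1\quad\text{for all }t.
\]
It is a bijective immersion and depends measurably on $(\omega^-,v)$. The dynamics sends affine parametrizations to affine parametrizations, and two affine parametrizations of one leaf differ by an affine map. We write $\Psi_{\omega,w}$ for those of stable leaves.

\smallskip\noindent\textbf{(P2) Conditional measures.}
There are measurable partitions $\xi_n$ of $\Omega$ into bounded subsets of unstable leaves such that, for a.e.\ point, every compact arc of its leaf lies in its $\xi_n$-atom for large $n$. The conditional measures of $\PP$ are the normalized restrictions of $\Phi_*\Leb$. In particular, a measurable set is null if and only if it meets a.e.\ leaf in a set of zero length.

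\smallskip\noindent\textbf{(P3) Absolute continuity.}
For a.e.\ $\omega$ there are countably many \emph{stable boxes}, with the following properties. A box $\cB$ is a family of disjoint arcs of stable leaves. In some $C^1$ chart $[-1,1]^2\to S$, these arcs are the graphs of a $C^1$-compact family of functions $[-1,1]\to(-1,1)$. For a.e.\ $x$, every compact arc of $W^s_\omega(x)$ lies in the interior of an arc of some box. The arcs $\ell\in\cB$ have a continuous family of affine parametrizations $\Psi$, and there is a finite measure $\tau$ on $\cB$ such that
\begin{equation}\label{eq:ac}
\int_I|\dot\gamma(u)\wedge\dot\Psi|\,du=\int_\cB\#\{u\in I:\gamma(u)\in\ell\}\,d\tau(\ell).
\end{equation}
Here $\gamma$ is any $C^1$ curve, and $I$ is any Borel set of parameters at which $\gamma$ crosses an arc of $\cB$ transversally.

The boxes are preimages of families of local stable manifolds through Pesin sets. Formula \eqref{eq:ac} restates the usual formula $\lim_n\|Df^n_\omega\dot\gamma_0\|/\|Df^n_\omega\dot\gamma_1\|$ for the Jacobian of the holonomy from $\gamma_0$ to $\gamma_1$. Indeed, area preservation gives $|\dot\gamma\wedge\dot\Psi|=\|Df^n_\omega\dot\gamma\|\,\|Df^n_\omega\dot\Psi\|\sin\alpha_n$, where $\alpha_n$ is the angle at time $n$. The last two factors are asymptotically the same at any two points of a leaf.

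\smallskip\noindent\textbf{(P4) Lyapunov charts.}
There is a measurable function $\epsilon>0$ on $\Omega$ with $\epsilon\circ F^{-1}\ge\epsilon/2$ such that the following holds for a.e.\ $(\omega,x)$. If $d(f^{-n}_\omega x,f^{-n}_\omega x')\le\epsilon(F^{-n}(\omega,x))$ for all $n\ge0$, then $x'\in W^u_\omega(x)$. Also, if $z\in W^s_\omega(x)\setminus\{x\}$, then the angle between $Df^n_\omega E^s_\omega(x)$ and the shortest geodesic from $f^n_\omega x$ to $f^n_\omega z$ tends to $0$.

\smallskip
A \emph{Lusin set} is a compact subset of $\Omega$ over which all measurable objects under discussion are continuous, with the $C^1_{\rm loc}$ topology on parametrizations. Lusin sets have measure arbitrarily close to $1$.

\subsection{Tangencies and recurrence}

\begin{lem}\label{lem:sard}
Let $\cB$ be a stable or unstable box and let $\gamma$ be a $C^1$ curve. Then $\tau$-a.e.\ arc of $\cB$ is nowhere tangent to $\gamma$.
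\end{lem}

\begin{proof}
In the chart, let $Y(z)$ be the $\tau$-measure of the set of arcs lying below $z$. The function $Y$ is constant on each arc. By \eqref{eq:ac} it is uniformly Lipschitz on vertical segments, and it sends $\tau$ to Lebesgue measure on an interval. If $\gamma$ is tangent to an arc at the parameter $u_0$, then $\gamma(u)$ is at vertical distance $o(|u-u_0|)$ from that arc. So $Y\circ\gamma$ has derivative zero at $u_0$. The values that a real function takes at points where its derivative vanishes form a null set.
\end{proof}

\begin{lem}\label{lem:rec}
For a.e.\ $(\omega,x)$, each half of $W^s_\omega(x)$ accumulates on every point of $W^s_\omega(x)$. Moreover, $W^s_\omega(x)$ crosses $W^u_\omega(x)$ transversally at some point other than $x$.
\end{lem}

\begin{proof}
Let $B\subset\Omega$ be measurable. We claim that for a.e.\ point of $B$, the set $\{s:(\omega,\Psi(s))\in B\}$ is essentially unbounded above and below. By (P2) this set has positive length. Where the claim fails, its finite essential extremes mark one or two points of the leaf. Let $B_R$ be the set of points at affine distance at most $R$ from a marked point, using the parameter with unit speed at the marked point. This set is bounded in every leaf. By the stable version of (P2), $\EE(1_{B_R}\mid\xi_n)\to0$ a.e. So $B_R$ is null for every $R$, which proves the claim.

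Apply the claim to the intersections of countably many Lusin sets with a countable base of $\Omega$. For a.e.\ $(\omega,x)$ we get $s_i\to+\infty$ such that $(\omega,\Psi(s_i))\to(\omega,x)$ within a Lusin set. Let $w_i$ be unit stable vectors at $\Psi(s_i)$ converging to a vector $w$. For each $R$, the arcs $\Psi_{\omega,w_i}([-R,R])$ converge in $C^1$ to $\Psi_{\omega,w}([-R,R])$. For large $i$ they do not contain $x$, since their speeds are bounded and $s_i$ is unbounded. Hence they lie in the positive half of the leaf. They also cross $W^u_\omega(x)$ transversally near $x$. The negative half is treated in the same way.
\end{proof}

\section{Homoclinic loops}\label{sec:loops}

We now assume that the unstable direction is non-random, say $E^u_\omega(x)=E(x)$.

\subsection{The unstable manifolds are non-random}

\begin{lem}\label{lem:nonrandom}
For a.e.\ $(\omega,\omega',x)$ and all nonzero $v\in E(x)$, we have $\Phi_{\omega,v}=\Phi_{\omega',v}$.
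\end{lem}

\begin{proof}
Fix typical $\omega$ and $\omega'$, and consider the unstable boxes of $\omega$. Call an arc of a box \emph{exceptional} if it has a one-sided neighborhood of $\tau$-measure zero. The exceptional arcs have $\tau$-measure zero, so their union is $m$-null by \eqref{eq:ac} and Fubini's theorem. Let $N\subset S$ be a null set containing this union, the points where an arc of a box is not tangent to $E$, and the points where $E^u_{\omega'}$ is undefined or differs from $E$.

For a.e.\ $x$, both $W=W^u_\omega(x)$ and $W'=W^u_{\omega'}(x)$ meet $N$ in zero length. All transverse crossings of $W'$ with arcs of a box occur in $N$. By \eqref{eq:ac} and Lemma \ref{lem:sard}, $\tau$-a.e.\ arc of each box is therefore disjoint from $W'$. Any $z\in W\cap W'$ is interior to an arc $\ell\subset W$ of some box, and $\ell$ is not exceptional. So arcs disjoint from $W'$ accumulate on $\ell$ from both sides, which forces $W'$ to follow $\ell$ near $z$. Thus the two leaves share an open arc around each of their common points.

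Write $\Phi=\Phi_{\omega,v}$ and $\Phi'=\Phi_{\omega',v}$. Let $\xi_n,\xi_n'$ be the partitions of $S$ given by (P2) for $\omega,\omega'$. For a.e.\ $x$ and large $n$, the set $\xi_n(x)\cap\xi'_n(x)$ contains an arc, so it has positive conditional measure in both atoms. The conditional measure of $m$ for $\xi_n\vee\xi_n'$ is then proportional to the restriction of $\Phi_*\Leb$, and also to that of $\Phi'_*\Leb$. As $\dot\Phi(0)=\dot\Phi'(0)$, the two parametrizations agree on every compact arc through $x$ common to both leaves. By the previous paragraph, the closed set $\{t\ge0:\Phi=\Phi'\text{ on }[-t,t]\}$ is also open.
\end{proof}

We may therefore write $\Phi_v$ for $\Phi_{\omega,v}$.

\subsection{Loops and their shape}\label{sub:shape}

\begin{dfn}
A \emph{loop} at $(\omega,x)$ is a pair of nonzero vectors $(v,w)\in E(x)\times E^s_\omega(x)$ such that $\Phi_v(1)=\Psi_{\omega,w}(1)$ and the two curves are transverse there. Its \emph{multiplier} is
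\[
J(v,w)=\frac{\dot\Phi_v(1)\wedge\dot\Psi_{\omega,w}(1)}{v\wedge w}\in\RR\setminus\{0\},
\]
where the signs are computed with an orientation transported along $\Psi_{\omega,w}$.
\end{dfn}

By Lemma \ref{lem:rec}, a.e.\ point has loops. By transversality, loops are isolated in $E(x)\times E^s_\omega(x)$. The dynamics sends loops to loops and preserves $|v\wedge w|$ and $J$. We say that we are in the \emph{flat case} if all loops at a.e.\ point have multiplier $1$, and in the \emph{non-flat case} otherwise.

Call a loop \emph{$A$-good} if $A^{-1}\le|v\wedge w|\le A$ and no other loop has the form $(tv,sw)$ with $t,s\in[e^{-1/A},e^{1/A}]$. Every loop is $A$-good for large $A$. Fix $A$ so that $A$-good loops exist with positive probability. In the non-flat case, require this for $A$-good loops with $J\ne1$. Set
\[
\cT(\omega,x)=\{v:(v,w)\text{ is an $A$-good loop at $(\omega,x)$ for some }w\}.
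\]
This set is equivariant. By the separation condition, the number of its elements with length in $[r,er]$ is bounded by a constant depending only on $A$. By ergodicity and the positivity of the exponent along $E$, it a.s.\ contains arbitrarily long vectors.

Let $\bar v(\omega,x)$ be a shortest element of $\cT(\omega,x)$ among those of length at least $1$. Ties are broken with a fixed measurable orientation of $E$. Define the \emph{shape}
\[
Z(\omega,x)=\{t\in\RR:t\bar v\in\cT\},\qquad Z_n=Z\circ F^n.
\]
It is a random discrete subset of $\RR\setminus\{0\}$. By Lemma \ref{lem:nonrandom} it depends only on $(\omega^+,x)$. Hence
\begin{equation}\label{eq:indep}
Z_n\text{ is independent of }(\omega_j)_{j<n}.
\end{equation}

Write $\bar v\circ F^n=r_n\,Df^n_\omega\bar v$. Then $r_n\in Z_0$ and $Z_n=Z_0/r_n$. The \emph{label} of $r_n$ consists of its sign and the signed number of steps from $1$ to $|r_n|$ in the ordered set $\{|t|:t\in Z_0\}$. The label, together with either $Z_0$ or $Z_n$, determines $r_n$. Elements of $\cT$ with length strictly between $\|\bar v\|$ and $\|r_n\bar v\|$ have length in $[L^{-|n|},L^{|n|}]$. So the label takes at most $C|n|$ values for $n\ne0$, and the conditional Shannon entropy satisfies
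\begin{equation}\label{eq:label}
H(Z_0\mid Z_n)\le\log(Cn),\qquad n\ge1.
\end{equation}

\subsection{The two cases}

In the next two lemmas, $\Phi=\Phi_{\bar v(\omega,x)}$.

\begin{lem}\label{lem:nonflat}
In the non-flat case, for a.e.\ $(\omega,x)$ there are $J\ne1$ and $t_i\in Z(\omega,x)$ with $|t_i|\to\infty$ such that $\Phi(t_i+u)\to\Phi(Ju)$ for every $u\in\RR$.
\end{lem}

\begin{proof}
On a set $B$ of positive measure, choose measurably an $A$-good loop $(v,w)$ such that $\|v\|$ is bounded below and $J(v,w)$ lies in a fixed compact subset of $\RR\setminus\{0,1\}$. Define $h(\omega,x)=(\omega,\Phi_v(1))$ on $B$. On each unstable leaf, $h$ is given by countably many stable holonomies from the leaf to itself. By (P2) and (P3), $h_*(\PP|_B)\ll\PP$.

Since $F$ preserves $\PP$, we can thus choose a Lusin set $K$ so large that the sets
\[
B_n=F^n\big(B\cap F^{-n}K\cap h^{-1}F^{-n}K\big),\qquad n\ge1,
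\]
all have measure at least $\PP(B)/2$. The points lying in infinitely many $B_n$ form a set of positive measure. Let $(\omega,x)$ be a typical such point, and let $\Psi$ be an affine parametrization of its stable leaf with $\Psi(0)=x$.

Pushing the chosen loops forward gives $A$-good loops $(t_i\bar v,s_i\dot\Psi(0))$ at $(\omega,x)$ with $|t_i|\to\infty$ and $(\omega,\Phi(t_i))\in K$. After passing to a subsequence, their multipliers $J_i$ converge to some $J\notin\{0,1\}$. The products $t_is_i$ are bounded, so $s_i\to0$ and $\Phi(t_i)=\Psi(s_i)\to x$. By continuity on $K$, the direction of $\dot\Phi(t_i)$ converges to $E(x)$. Since
\[
\dot\Phi(t_i)\wedge\dot\Psi(s_i)=J_i\,\dot\Phi(0)\wedge\dot\Psi(0),
\]
we get $\dot\Phi(t_i)\to J\bar v$. Using continuity on $K$ again,
\[
\Phi(t_i+u)=\Phi_{\dot\Phi(t_i)}(u)\longrightarrow\Phi_{J\bar v}(u)=\Phi(Ju).
\]
The conclusion of the lemma is an $F$-invariant property, so it holds almost everywhere.
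\end{proof}

\begin{lem}\label{lem:flat}
In the flat case, for a.e.\ $(\omega,x)$ there is $\delta>0$ such that $\Phi(u+1)\in W^s_\omega(\Phi(u))$ for a.e.\ $u\in(0,\delta)$.
\end{lem}

\begin{proof}
By (P2), we may assume that $(\omega,\Phi(u))$ is typical for a.e.\ $u$. We may also assume that $(\omega,x)$ lies in a Lusin set $K$ and is a density point of $K$ along $\Phi$. Let $(\bar v,w)$ be a loop, and choose a small $\delta>0$ with $(\omega,\Phi(\delta))\in K$.

The stable leaf of $\Phi(\delta)$ contains an arc which is $C^1$-close to the embedded arc $\Psi_{\omega,w}([-1,2])$ and disjoint from it. This arc crosses $\Phi$ at a parameter $1+\delta'$ near $1$, and $\delta'>0$ because $J(\bar v,w)>0$. In a tubular neighborhood of $\Psi_{\omega,w}([-1,2])$ we obtain a closed rectangle $R$. Its bottom is $\Phi([0,\delta])$, its top is $\Phi([1,1+\delta'])$, and its lateral sides are stable arcs.

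By Lemma \ref{lem:sard} and \eqref{eq:ac}, for a.e.\ $u\in(0,\delta)$ the stable leaf of $\Phi(u)$ is nowhere tangent to $\Phi$. One half of this leaf enters $R$ at $\Phi(u)$. By Lemma \ref{lem:rec} it accumulates on the other half, so it must leave $R$. Consider its first return to $\partial R$. This point is not on a lateral side, because stable leaves are injectively immersed and distinct leaves are disjoint. It is not on the bottom, because that would give a loop with negative multiplier. So it is a point $\Phi(1+g(u))$ of the top.

These stable arcs are disjoint in $R$, so $g$ is increasing. The same argument applies starting from the top. Together with \eqref{eq:ac}, it shows that $g$ is a bijection between subsets of full measure of $(0,\delta)$ and $(0,\delta')$. All multipliers equal $1$, so \eqref{eq:ac} also shows that $g$ preserves Lebesgue measure. Hence $g(u)=u$.
\end{proof}

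\section{Proof of Theorem \ref{thm:C}}\label{sec:C}

We keep the setting of Section \ref{sec:loops}. We use the conditional mutual information $I(\,\cdot\,;\,\cdot\mid\cdot\,)$ of random variables with values in standard Borel spaces. It satisfies the chain rule and the data processing inequality, and it is continuous along increasing sequences of $\sigma$-algebras in its second argument \cite{Pin64}. Symbols such as $\omega_{[a,b)}$ and $\omega_{<a}$ denote blocks of coordinates.

\subsection{An information estimate}

We first code the unstable leaf by a process of finite entropy, following Ma\~n\'e \cite{Man81}. Choose $\epsilon_0>0$ so that $B=\{\epsilon\ge\epsilon_0\}$ has positive measure, with $\epsilon$ as in (P4). For each $n\ge1$, partition $S$ into at most $C^n$ cells of diameter at most $\epsilon_0(2L)^{-n}$. Let $Q(\omega,x)$ record the following data:
\begin{itemize}
\item the label of $r_1\circ F^{-1}$;
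\item whether $(\omega,x)\in B$, and if so, its first return time $n$ to $B$ under $F^{-1}$ and the cell of the $n$-th partition containing $x$.
\end{itemize}
The return time is integrable by Kac's lemma, so $H(Q)<\infty$. Put $Q_j=Q\circ F^j$ and
\[
G=(\omega^-,Z_0,Q_0,Q_{-1},Q_{-2},\dots).
\]
The next lemma is a variant of Pinsker's formula.

\begin{lem}\label{lem:info}
$I(\omega_{[0,n)};G)=o(n)$.
\end{lem}

\begin{proof}
Let $\cH_j$ be the $\sigma$-algebra generated by $Z_0,Q_1,\dots,Q_j$. Because of the labels, it is also generated by $Z_j,Q_1,\dots,Q_j$. Fix $i\ge0$ and $n\ge1$, and define
\begin{align*}
a_j&=I(\omega_{[i+j,i+n)};\cH_j\mid\omega_{<i+j}),\\
b_j&=I(\omega_{i+j};\cH_j\mid\omega_{<i+j}),\\
c_j&=H(Q_{j+1}\mid\cH_j,\omega_{\le i+j})-H(Q_{j+1}\mid\cH_j,\omega).
\end{align*}
By \eqref{eq:indep} and \eqref{eq:label},
\[
a_j\le H(Z_0\mid Z_{i+n})+jH(Q)\le\log(C(i+n))+jH(Q).
\]
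For $0\le j<n$, the chain rule gives
\[
a_j-b_j=I(\omega_{(i+j,i+n)};\cH_j\mid\omega_{\le i+j})\ge a_{j+1}-c_j.
\]
Summing over $j$, we obtain
\begin{equation}\label{eq:sum}
\sum_{j<n}b_j\le\log(C(i+n))+\sum_{j<n}c_j.
\end{equation}
The numbers $b_j$ and $c_j$ do not depend on $n$. Shifting time by $j$ shows that, as $j\to\infty$,
\[
b_j\to I(\omega_i;G\mid\omega_{<i}),\qquad c_j\to e_i:=H(Q_1\mid G,\omega_{\le i})-H(Q_1\mid G,\omega).
\]
Dividing \eqref{eq:sum} by $n$ gives $I(\omega_i;G\mid\omega_{<i})\le e_i$. Since $H(Q)<\infty$, martingale convergence gives $e_i\to0$. Finally, $\omega^-$ is part of $G$ and is independent of $\omega^+$. Hence
\[
I(\omega_{[0,n)};G)=\sum_{i<n}I(\omega_i;G\mid\omega_{<i})\le\sum_{i<n}e_i=o(n).\qedhere
\]
\end{proof}

\subsection{Guessing two points of a stable leaf}

Let $(\omega,x)$ and $(\omega',x')$ be two random points, each with law $\PP$, which have the same value of $G$ and are conditionally independent given it. Write $\bar v=\bar v(\omega,x)$, $\bar v'=\bar v(\omega',x')$ and $\Phi=\Phi_{\bar v}$.

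\begin{lem}\label{lem:copy}
Almost surely there is $T\in\RR$ such that $\Phi_{\bar v'}(t)=\Phi(T+t)$ for all $t$. In the non-flat case, $T=0$.
\end{lem}

\begin{proof}
The two words have the same past, and the two points have the same $Q_j$ for $j\le0$. Consider a time at which the backward orbit of $(\omega,x)$ visits $B$, with return time $n$. For $0\le j\le n$, after $j$ further backward steps the two points are at distance at most $L^j\epsilon_0(2L)^{-n}\le2^{-j}\epsilon_0$. So (P4) applies from the first visit on, and $x'\in W^u_\omega(x)$. By (P1), $\Phi_{\bar v'}(t)=\Phi(T+\kappa t)$ for some $T$ and $\kappa$.

Let $v_n$ and $v_n'$ be the values of $\bar v$ at $F^{-n}(\omega,x)$ and $F^{-n}(\omega',x')$. The numbers $r_{-n}$ are determined by $G$, so they are the same for the two points. Therefore
\begin{equation}\label{eq:kappa}
v'_n=\kappa\,r_{-n}\,Df^{-n}_\omega\dot\Phi(T)=\kappa\,\dot\Phi_{v_n}(T/r_{-n}).
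\end{equation}
Take a Lusin set $K$ with $\PP(K)>1/2$. By the ergodic theorem, the two backward orbits lie in $K$ simultaneously for infinitely many $n$. They are also asymptotic in $\Omega$, because the pasts agree and $x'\in W^u_\omega(x)$. Along a subsequence of these times, $v_n$ and $v_n'$ thus converge to the same nonzero vector, and $|r_{-n}|\to\infty$. Now \eqref{eq:kappa} gives $\kappa=1$.

In the non-flat case, take $t_i$ and $J$ from Lemma \ref{lem:nonflat}. The shapes agree, so there are $A$-good loops $(t_i\bar v',w_i)$ at $(\omega',x')$. Their areas are bounded, so $w_i\to0$ and
\[
\Phi(JT)=\lim_i\Phi(t_i+T)=\lim_i\Psi_{\omega',w_i}(1)=x'=\Phi(T).
\]
Since $\Phi$ is injective and $J\ne1$, we get $T=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
By time reversal, it suffices to assume that $E^u$ is non-random and prove that $E^s$ is non-random. Let $U=0$ in the non-flat case. In the flat case, let $U$ be a standard Gaussian variable independent of everything else. Define
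\[
y=\Phi_{\bar v'}(U)=\Phi(T+U),\qquad z=\Phi_{\bar v'}(U+1)=\Phi(T+U+1).
\]
Then $y\ne z$. Moreover, the law of $(\omega,y)$ is absolutely continuous with respect to $\PP$, and the event $\{z\in W^s_\omega(y)\}$ has positive probability. In the non-flat case these two facts hold because $T=0$. In the flat case they follow from (P2) and Lemma \ref{lem:flat}, since $T+U$ has a positive density given $(\omega,x)$.

The pair $(y,z)$ is conditionally independent of $\omega$ given $G$. By Lemma \ref{lem:info},
\begin{equation}\label{eq:guess}
I(\omega_{[0,n)};(y,z))=o(n).
\end{equation}

Let $\Theta_j$ be the direction at $f^j_\omega y$ of a measurably chosen shortest geodesic to $f^j_\omega z$. It is a point of the projective bundle $\mathrm PTS$ and a function of $(y,z,\omega_{[0,j)})$. Let $a$ be a bounded measurable function on $\cD_L$ with $\int a\,d\mu=0$, and let $b$ be a continuous function on $\mathrm PTS$. Set
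\[
M_n=\sum_{j<n}a(\omega_j)\,b(\Theta_j).
\]
If $(y,z)$ were independent of $\omega_{[0,n)}$, this would be a martingale with bounded increments. By Azuma's inequality, for each $\alpha>0$ the event $\{|M_n|>\alpha n\}$ therefore has probability at most $2e^{-cn}$ under the product of the two marginal laws, with $c>0$.

For any probability measures $P,P'$ and any event $\mathcal E$, the relative entropy of $P$ with respect to $P'$ is at least $P(\mathcal E)\log(1/P'(\mathcal E))-\log2$. With \eqref{eq:guess}, this shows that $M_n/n\to0$ in probability under the true law.

Let $\Theta(\omega,x)=E^s_\omega(x)\in\mathrm PTS$. On the event $\{z\in W^s_\omega(y)\}$, property (P4) and the ergodic theorem give $M_n/n\to\int a(\omega_0)b(\Theta)\,d\PP$. So this integral vanishes for all $a$ and $b$. In other words, $\Theta$ is independent of $\omega_0$.

Let $\eta$ be the law of $\Theta$. The variable $\Theta\circ F^n=Df^n_\omega\Theta$ has law $\eta$ and is independent of $\omega_{[0,n)}$. Taking $n=1$ and conditioning on $\omega_0$, we get $(Df)_*\eta=\eta$ for $\mu$-a.e.\ $f$. It follows that $\Theta=(Df^n_\omega)^{-1}(\Theta\circ F^n)$ has conditional law $\eta$ given $\omega_{[0,n)}$, for every $n$. Thus $\Theta$ is independent of $\omega^+$. For a.e.\ $\omega$, the lift of $m$ to the graph of $E^s_\omega$ is therefore the same measure $\eta$, and $E^s$ is non-random.
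\end{proof}

\subsection{Two consequences}

\begin{proof}[Proof of Corollary \ref{cor:det}]
Let $\mu=(1-t)\delta_f+t\delta_g$ with $t>0$ small. Then $m$ is ergodic, and $E^u_f$ is an invariant line field with positive exponent. So it is the unstable direction of $\mu$. By Theorem \ref{thm:C}, the stable direction of $\mu$ is a line field preserved by both $f$ and $g$. Being $f$-invariant and transverse to $E^u_f$, it equals $E^s_f$.
\end{proof}

\begin{cor}\label{cor:noinv}
Let $\mu\in\cP_L$ be UEF and supported on $\Diff^2_m(S)$. No probability measure on $\mathrm PTS$ that projects to $m$ is invariant under $Df$ for $\mu$-a.e.\ $f$.
\end{cor}

\begin{proof}
By Theorem \ref{thm:erg} and UEF, $m$ is ergodic with exponents $\pm\lambda\ne0$. Suppose that $\eta$ is such a measure. Then $\mu^\ZZ\times\eta$ is invariant under the projective extension of $F$. By Poincar\'e recurrence it is carried by the two Oseledets directions. By ergodicity, there is a constant $a$ such that the fiber measures of $\eta$ satisfy
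\[
a\,\delta_{E^u_\omega(x)}=\eta_x-(1-a)\,\delta_{E^s_\omega(x)}\quad\text{a.e.}
\]
The left side depends only on $(\omega^-,x)$ and the right side only on $(\omega^+,x)$. Hence $E^u$ is non-random if $a>0$, and $E^s$ is non-random if $a=0$. By Theorem \ref{thm:C}, $E^s$ is non-random in both cases. Integrating the UEF inequality along $E^s$ gives $-N\lambda>0$, a contradiction.
\end{proof}

\section{A Lasota--Yorke inequality}\label{sec:LY}

From now on $\mu$ is as in Theorem \ref{thm:A}. The map $\mu'\mapsto\frac12(\mu'+\delta_{\id})$ is continuous and does not change stationary measures. It preserves \eqref{eq:moment} by the binomial formula. In proving Theorem \ref{thm:A} we may and do assume that $\mu(\{\id\})\ge1/2$.

Let $P_{\mu'}\phi=\int\phi\circ f\,d\mu'(f)$. These operators are uniformly bounded on $L^2(m)$, and $P_{\mu'}\to P_\mu$ strongly as $\mu'\to\mu$. Since $P_\mu$ is the average of the identity and a contraction, $\|P_\mu^j(1-P_\mu)\|\to0$. By ergodicity, it follows that $P^j_\mu\phi\to m(\phi)$ in $L^2$ for every $\phi\in L^2$.

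Fix $s=\delta/2$, where $\delta<1$ satisfies \eqref{eq:moment}. Set
\[
[\phi]^2=\iint\frac{|\phi(x)-\phi(y)|^2}{d(x,y)^{2+2s}}\,dm(x)\,dm(y),\qquad\|\phi\|_{H^s}=[\phi]+\|\phi\|_2.
\]
Recall that $\|\phi-m(\phi)\|_2\le C[\phi]$, that $[\,|\phi|\,]\le[\phi]$, and that $H^s$ embeds compactly in $L^2$. The following estimate is essentially that of \cite{DD25}; see also \cite{BZ26}. We include a proof for $C^2$ maps and weak* perturbations.

\begin{lem}\label{lem:gap}
There are $C>0$ and $\theta<1$ such that, for all $\mu'$ near $\mu$, all $j\ge0$ and all $\phi\in H^s$,
\[
\|P^j_{\mu'}\phi-m(P^j_{\mu'}\phi)\|_{H^s}\le C\theta^j\|\phi\|_{H^s}.
\]
\end{lem}

\begin{proof}
Write $P=P_{\mu'}$. Fix $n$, let $\EE$ denote integration over $f$ with respect to $(\mu')^{*n}$, and put
\[
\kappa_n(\mu')=\sup_{x\in S,\ \|\xi\|=1}\EE\big[|\det Df(x)|^{-1}\,\|Df(x)^{-\top}\xi\|^{-2s}\big].
\]

\emph{Step 1: we show that $[P^n\phi]^2\lesssim\kappa_n(\mu')[\phi]^2$.} Here $\lesssim$ allows a factor depending only on $s$, and an additive error $C_n\|\phi\|_2^2$ with $C_n$ independent of $\mu'$.

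If finitely many Lipschitz functions satisfy $\sum_q\chi_q^2=1$, then for real $\phi$,
\[
\sum_q|(\chi_q\phi)(x)-(\chi_q\phi)(y)|^2=|\phi(x)-\phi(y)|^2+\phi(x)\phi(y)\sum_q|\chi_q(x)-\chi_q(y)|^2.
\]
So $\sum_q[\chi_q\phi]^2$ and $[\phi]^2$ differ by $O(\|\phi\|_2^2)$.

Choose such functions $\chi_q$ supported in balls $B(x_q,r)$, and write $A=Df(x_q)$. Take $r=r(n)$ so small that, for all $q$ and $f$, the chart $\exp_{x_q}$ on $B(0,2r)$ and the chart $f\circ\exp_{x_q}\circ A^{-1}$ on $AB(0,2r)$ are $2$-bi-Lipschitz. Let $\psi_{f,q}$ be the function $(\chi_q\circ f^{-1})\phi$ read in the second chart. Then $\chi_qP^n\phi$, read in the first chart, is $\EE[\psi_{f,q}\circ A]$.

On $\RR^2$, the quantity $[\psi]^2$ is a constant multiple of $\int\|\xi\|^{2s}|\widehat\psi|^2d\xi$. The Cauchy--Schwarz inequality gives
\[
\|\xi\|^{2s}\left|\EE\frac{\widehat\psi_{f,q}(A^{-\top}\xi)}{|\det A|}\right|^2\le\kappa_n\,\EE\frac{\|A^{-\top}\xi\|^{2s}\,|\widehat\psi_{f,q}(A^{-\top}\xi)|^2}{|\det A|}.
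\]
Integrating in $\xi$ and summing over $q$, we get
\[
[P^n\phi]^2\lesssim\sum_q[\chi_qP^n\phi]^2\lesssim\kappa_n\EE\sum_q[\psi_{f,q}]^2\lesssim\kappa_n\EE\sum_q[(\chi_q\circ f^{-1})\phi]^2\lesssim\kappa_n[\phi]^2.
\]

\emph{Step 2: iteration.} If $|\det A|=1$, then $\|A^{-\top}\xi\|=\|A\xi^\perp\|$. So $\kappa_n(\mu)\to0$ by \eqref{eq:moment}. Also, $\kappa_n$ is continuous on $\cP_L$. Hence there are $n$ and $C$ such that, for all $\mu'$ near $\mu$,
\[
[P^n\phi]\le\tfrac12[\phi]+C\|\phi-m(\phi)\|_2.
\]
Iterating gives
\[
[P^{nl}\phi]\le2^{-l}[\phi]+C\sum_{j<l}2^{j+1-l}\,\|P^{nj}\phi-m(P^{nj}\phi)\|_2.
\]
The set $\{\phi:[\phi]\le1,\ m(\phi)=0\}$ is compact in $L^2$. On this set, the right side tends to $0$ uniformly as $l\to\infty$ when $\mu'=\mu$. Fix $l$ for which it is at most $1/4$. By strong convergence, it is at most $1/2$ for all $\mu'$ near $\mu$. Thus $[P^{nl}\phi]\le\frac12[\phi]$ for all $\phi$. The operators $P_{\mu'}$ are uniformly bounded for the seminorm $[\,\cdot\,]$, so the lemma follows.
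\end{proof}

\section{Almost invariant functions}\label{sec:almost}

\subsection{Defect measures}

Let $g_k$ converge weakly to $0$ in $L^2(m)$. By \cite{Tar90,Ger91}, along a subsequence there is a finite measure $\eta$ on the projective cotangent bundle with the following property. In any smooth chart sending $m$ to Lebesgue measure,
\[
\int b(\xi)\,|\widehat{\chi g_k}(\xi)|^2\,d\xi\longrightarrow\int\chi(x)^2\,b(\xi)\,d\eta(x,\xi).
\]
Here $\chi$ is real, continuous and compactly supported in the chart, and $b$ is even, homogeneous of degree $0$ and smooth away from $0$. The \emph{defect measure} $\eta$ projects to the weak* limit of $g_k^2m$. Taking kernels identifies the projective cotangent bundle with $\mathrm PTS$, compatibly with the action of diffeomorphisms.

\begin{lem}\label{lem:defect}
Let $f_k\to f$ in $\cD_L$, where $f$ preserves $m$. If $\|g_k\circ f_k^{-1}-g_k\|_2\to0$, then $\eta$ is invariant under $Df$.
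\end{lem}

\begin{proof}
Let $b(D)$ be the Fourier multiplier with real symbol $b$, and set $q_b(\psi)=\langle b(D)\psi,\psi\rangle$. Calder\'on's commutator theorem \cite{Cal65} states that
\[
\|[b(D),Y\cdot\nabla]\|_{L^2\to L^2}\le C_b\|DY\|_\infty
\]
for Lipschitz vector fields $Y$ on $\RR^2$.

Let $X\colon\RR^2\to\RR^2$ be $C^1$ with $\|DX\|_\infty\le1/2$. For real $\psi\in C^\infty_c$, set $\psi_t=\psi\circ(\id+tX)^{-1}$ and $Y_t=X\circ(\id+tX)^{-1}$. Then $\partial_t\psi_t=-Y_t\cdot\nabla\psi_t$, and integration by parts gives
\[
\tfrac{d}{dt}q_b(\psi_t)=\langle[Y_t\cdot\nabla,b(D)]\psi_t,\psi_t\rangle+\langle(\operatorname{div}Y_t)\,b(D)\psi_t,\psi_t\rangle.
\]
Integrating in $t$ and using density, we get for all real $\psi\in L^2$,
\begin{equation}\label{eq:calderon}
|q_b(\psi\circ(\id+X)^{-1})-q_b(\psi)|\le C_b'\|DX\|_\infty\|\psi\|_2^2.
\end{equation}

Now let $\chi$ be supported in a ball of small radius $r$ around $x_0$. Use charts from a fixed finite atlas, translated so that $x_0$ and $f(x_0)$ are at the origin. Put $A=Df(x_0)$. For large $k$, on this ball we have $f_k=(\id+X_k)\circ A$, where $X_k$ extends to $\RR^2$ with $\|DX_k\|_\infty=O(r)$. By hypothesis, $(\chi\circ f^{-1})g_k-(\chi g_k)\circ f_k^{-1}\to0$ in $L^2$. Apply \eqref{eq:calderon} to $\psi=(\chi g_k)\circ A^{-1}$ and let $k\to\infty$. This gives
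\[
\int(\chi\circ f^{-1})^2\,b(\xi)\,d\eta=\int\chi^2\,b(A^{-\top}\xi)\,d\eta+O_b(r)\int\chi^2\,d\eta.
\]
Any nonnegative continuous function supported in a chart is a finite sum of such functions $\chi^2$. Summing and letting $r\to0$ proves the lemma.
\end{proof}

\subsection{Subsolutions are almost constant}

We will absorb Jacobians into the driving measure as follows. Let $\mu_k\to\mu$, and let $w(f)=\max_S(\Jac f)^q$ for some $q\in\RR$. The function $w$ is bounded and continuous on $\cD_L$, and equals $1$ on $\supp\mu$. Hence
\begin{equation}\label{eq:weight}
\mu_k(w)\to1\qquad\text{and}\qquad w\mu_k/\mu_k(w)\to\mu.
\end{equation}

\begin{prop}\label{prop:almost}
Let $\mu_k\to\mu$ in $\cP_L$, and let $\delta_k\to0$ be positive. Let $h_k\ge0$ be functions in $L^\infty(m)$ with $\|h_k\|_2=1$ and
\begin{equation}\label{eq:sub}
h_k\le(1+\delta_k)\int h_k\circ f^{-1}\,d\mu_k(f)+\delta_k\quad\text{a.e.}
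\end{equation}
Then $h_k\to1$ in $L^2(m)$.
\end{prop}

\begin{proof}
\emph{Step 1: the measures $\nu_k=h_k^2m$ converge weakly to $m$.} Square \eqref{eq:sub}, use Jensen's inequality and change variables. By \eqref{eq:weight}, there are measures $\widetilde\mu_k\to\mu$ such that $P_k=P_{\widetilde\mu_k}$ satisfies
\[
\nu_k(\phi)\le(1+o(1))\,\nu_k(P_k\phi)+o(1)\,m(\phi),\qquad m(P_k\phi)\le(1+o(1))\,m(\phi),
\]
uniformly in $\phi\ge0$. Let
\[
N_k=\sup\{\nu_k(\phi):\phi\ge0,\ \|\phi\|_{H^s}\le1\}.
\]
It is finite because $h_k$ is bounded. Iterate the first inequality $j$ times, and bound $P_k^j\phi$ by $m(P^j_k\phi)+|P^j_k\phi-m(P^j_k\phi)|$. For each fixed $j$, Lemma \ref{lem:gap} gives
\[
\nu_k(\phi)\le(1+o(1))\big(m(\phi)+C\theta^jN_k\|\phi\|_{H^s}\big),\qquad\phi\ge0.
\]
Choosing $j$ with $C\theta^j\le1/2$ shows that $\limsup N_k\le2$. Letting $k\to\infty$ and then $j\to\infty$ gives $\limsup\nu_k(\phi)\le m(\phi)$ for smooth $\phi\ge0$. Since the $\nu_k$ are probability measures, $\nu_k\to m$.

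\emph{Step 2: almost invariance.} Pairing \eqref{eq:sub} with $h_k$ gives $\int\langle h_k\circ f^{-1},h_k\rangle\,d\mu_k\ge1-o(1)$. By \eqref{eq:weight}, $\int\|h_k\circ f^{-1}\|_2^2\,d\mu_k\le1+o(1)$. Therefore
\[
\int\|h_k\circ f^{-1}-h_k\|_2^2\,d\mu_k(f)\longrightarrow0.
\]
Every neighborhood of a point of $\supp\mu$ has $\mu_k$-measure bounded below for large $k$. So for each $f\in\supp\mu$ there are $f_k\to f$ in $\cD_L$ with $\|h_k\circ f_k^{-1}-h_k\|_2\to0$.

\emph{Step 3: no oscillation.} Consider any weakly convergent subsequence of $(h_k)$. By Step 2, its limit is invariant under $\supp\mu$. By ergodicity it is a constant $a\in[0,1]$. The functions $g_k=h_k-a$ converge weakly to $0$, and $g_k^2m\to(1-a^2)m$ by Step 1. By Step 2 and Lemma \ref{lem:defect}, a defect measure of $(g_k)$ is invariant under $\supp\mu$. It projects to $(1-a^2)m$, so Corollary \ref{cor:noinv} forces $a=1$. Thus $h_k\to1$ weakly. Since $\|h_k\|_2=1$, the convergence is strong.
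\end{proof}

\section{Proof of the other main theorems}\label{sec:main}

\subsection{Moments of approximate densities}

Let $\cL_{\mu'}u=\int(\Jac f^{-1})\,u\circ f^{-1}\,d\mu'(f)$ be the transfer operator. For $0<t<1$, define
\[
u_{\mu',t}=(1-t)\sum_{n\ge0}t^n\cL_{\mu'}^n1.
\]
This is a probability density, and it satisfies $u_{\mu',t}=t\cL_{\mu'}u_{\mu',t}+1-t$.

\begin{lem}\label{lem:moments}
For every real $q$ with $|q|\ge1$, we have $m(u_{\mu',t}^{2q})\to1$ as $(\mu',t)\to(\mu,1)$.
\end{lem}

\begin{proof}
By Jensen's inequality these integrals are at least $1$. Take sequences $\mu_k\to\mu$ and $t_k\to1$, and write $\bar u_k=u_{\mu_k,t_k}$. If $q\le-1$, let $u_k=\bar u_k$. If $q\ge1$, let $u_k$ be a partial sum of the series, so long that
\[
\|u_k-\bar u_k\|_1\le1/k\qquad\text{and}\qquad m(u_k^{2q})\ge\min\{2,m(\bar u_k^{2q})\}-1/k.
\]
A partial sum satisfies $u_k\le t_k\cL_{\mu_k}u_k+1-t_k$. In both cases $u_k^q$ is bounded, and convexity gives
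\[
u_k^q\le t_k\int(\Jac f^{-1})^q\;u_k^q\circ f^{-1}\,d\mu_k(f)+1-t_k.
\]
Let $c_k=\|u_k^q\|_2$. It suffices to show that $c_k\to1$. By Jensen's inequality, $c_k\ge m(u_k)^q\to1$. Bound the Jacobian factor by its maximum and use \eqref{eq:weight}. Proposition \ref{prop:almost} then gives $u_k^q/c_k\to1$ in $L^2$.

For $q=1$, integrating shows that $c_k\to1$. It follows that $\bar u_k\to1$ in measure. For general $q$, both $u_k^q$ and $u_k^q/c_k$ therefore tend to $1$ in measure, and again $c_k\to1$.
\end{proof}

\subsection{Proof of the theorems}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Lemma \ref{lem:moments} with $q=1$, for $\mu'$ near $\mu$ the functions $u_{\mu',t}$ stay bounded in $L^2$ as $t\to1$. Let $\rho_{\mu'}$ be a weak limit point. Since $\|\cL_{\mu'}u_{\mu',t}-u_{\mu',t}\|_1\le2(1-t)$, the measure $\nu_{\mu'}=\rho_{\mu'}m$ is a stationary probability measure.

For $|q|\ge1$, the functional $u\mapsto m(u^{2q})$ on nonnegative functions is convex and lower semicontinuous, hence weakly lower semicontinuous. So Lemma \ref{lem:moments} gives
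\[
\limsup_{\mu'\to\mu}m(\rho_{\mu'}^{2q})\le1\qquad\text{whenever }|q|\ge1.
\]
The case $q=-1$ proves (2). The case $q=1$ gives $\rho_{\mu'}\to1$ in $L^2$. The remaining cases give the uniform integrability needed for (3).

We turn to (1). For smooth $\phi$, stationarity and Lemma \ref{lem:gap} give
\[
\nu_{\mu'}(\phi)=m(\rho_{\mu'}P^j_{\mu'}\phi)=m(P^j_{\mu'}\phi)+O(\theta^j).
\]
Using Lemma \ref{lem:gap} once more, we obtain
\begin{equation}\label{eq:mix}
P^j_{\mu'}\phi\longrightarrow\nu_{\mu'}(\phi)\quad\text{in }L^2(m).
\end{equation}

Let $\nu$ be an ergodic $\mu'$-stationary measure, with exponents $\lambda_1\ge\lambda_2$. Since UEF is open, $\lambda_1\ge c$ for some $c>0$ independent of $\nu$ and of $\mu'$ near $\mu$. After shrinking $\cV$,
\[
|\lambda_1+\lambda_2|\le\int\|\log\Jac f\|_\infty\,d\mu'(f)<c.
\]
So $\lambda_2<0$. The stable direction is random, since otherwise integrating the UEF inequality along it would give $\lambda_2>0$. By Theorem \ref{thm:BH}, $\nu$ is finitely supported or SRB.

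Suppose that $\nu$ is SRB. By absolute continuity of the stable lamination \cite{LQ95}, the set $B$ of pairs $(\omega^+,x)$ whose forward orbit equidistributes to $\nu$ has positive measure for $\PP'=(\mu')^\NN\times m$. If $h$ is a bounded function of $(\omega_{[0,l)},x)$, then \eqref{eq:mix} gives
\[
\int h\cdot\phi(f^j_\omega x)\,d\PP'=\int h\cdot(P_{\mu'}^{j-l}\phi)(f^l_\omega x)\,d\PP'\longrightarrow\nu_{\mu'}(\phi)\int h\,d\PP'.
\]
By approximation in $L^1$, the same limit holds for $h=1_B$. Averaging over $j$ gives $\nu(\phi)\PP'(B)=\nu_{\mu'}(\phi)\PP'(B)$. Hence $\nu=\nu_{\mu'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
We use the Margulis function argument of \cite{Chu20}. Here we no longer assume that $\mu(\{\id\})\ge1/2$. By \eqref{eq:moment} and the $C^2$ bound, there are $n$ and $b$ such that, for all $\mu'$ near $\mu$ and all $x\ne y$,
\[
\int d(fx,fy)^{-\delta}\,d(\mu')^{*n}(f)\le\tfrac12d(x,y)^{-\delta}+b.
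\]
Let $O$ be a finite $\Gamma_{\mu'}$-orbit, and set $V_O(x)=\sum_{y\in O}d(x,y)^{-\delta}$. Each element of $\Gamma_{\mu'}$ permutes $O$. Hence
\begin{equation}\label{eq:margulis}
P^n_{\mu'}V_O\le\tfrac12V_O+b\,|O|\quad\text{on }S\setminus O.
\end{equation}
In particular, the average of $V_O$ over any other finite orbit is at most $2b|O|$. So orbits of bounded cardinality are uniformly separated, and there are only countably many finite orbits.

Suppose that $x$ has infinite orbit. By \eqref{eq:margulis}, $\sup_jP^j_{\mu'}V_O(x)<\infty$ for each finite orbit $O$. Every limit point of the averages in the theorem is therefore a stationary measure giving no mass to finite orbits. By Theorem \ref{thm:A}(1) and the ergodic decomposition, it equals $\nu_{\mu'}$. This measure has full support by Theorem \ref{thm:A}(2), so the orbit of $x$ is dense.
\end{proof}

\end{document}
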